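\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\state}[1]{\varphi[#1]}
\newcommand{\mf}[1]{\mathbb{#1}}
\newcommand{\mb}[1]{\mathbf{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title[Multiple integrals of free L\'evy processes]{Multiple integrals of free L\'evy processes have no singular continuous spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary 46L54; Secondary 60G51, 60H05}

\newtheorem*{Main}{Main Theorem}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}

\theoremstyle{definition}
\newtheorem{Defn}{Definition}
\newtheorem{Notation}[Defn]{Notation}

\theoremstyle{remark}
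\newtheorem{Remark}{Remark}
\newtheorem{Ex}[Remark]{Example}


\begin{document}

\begin{abstract}
We show that a self-adjoint finite sum of multiple integrals, with bounded kernels, of a free L\'evy process with bounded jumps has at most one atom and no singular continuous spectrum. Unless the process is compound Poisson with drift, every such non-constant sum has a density.
\end{abstract}

\maketitle

\section{Introduction}

Let $X(t)$, $0 \leq t \leq 1$, be a free L\'evy process, that is, a stationary self-adjoint process with freely independent increments, and suppose that its values are bounded operators. To a function $f$ of $n$ variables there corresponds a multiple integral, written formally as
\begin{equation*}
\psi_n(f) = \int_{\substack{[0,1)^n \\ s_i \neq s_j}} f(s_1, \ldots, s_n) \, dX(s_1) \cdots dX(s_n).
\end{equation*}
For $f = 1$ these are the higher stochastic measures of \cite{Ans00, Ans02}. For the free Brownian motion they are the Wigner integrals of \cite{BS98}, and for the free Poisson process they were studied in \cite{BP14}. Our problem is to find the Lebesgue decomposition of the distribution of a self-adjoint sum
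\begin{equation*}
F = f_0 + \psi_1(f_1) + \ldots + \psi_d(f_d).
\end{equation*}

For the classical Brownian motion, a non-constant sum of this kind has a density \cite{Shi80}. With jumps this fails already for $d=1$: the Poisson distribution has infinitely many atoms, and an infinitely divisible distribution can be singular continuous \cite[Section 27]{Sat99}. In the free case the first order is much more regular, since a freely infinitely divisible distribution has at most one atom \cite{BV93} and no singular continuous part \cite{BB04}; see \cite{HW22} for finer results. For higher orders, Nourdin and Peccati \cite{NP13} asked whether Wigner integrals can have atoms. Mai \cite{Mai15} showed that they cannot, and conjectured that they have densities. If the kernels are step functions, $F$ is a polynomial in free variables. The atoms of such polynomials are described in \cite{SS15, ACSY21}, and further regularity follows when the variables have algebraic Cauchy transforms \cite{SS15, And14}, a dual system \cite{CS16}, or finite free Fisher information \cite{BM18}. Increments of a process with jumps need not satisfy any of these conditions, and absolute continuity does not pass to the limit from step functions. We know of no earlier result for general kernels of order $d \geq 2$ in the presence of jumps.

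In this paper we show that the first-order picture persists in all orders, for every process as above and all bounded kernels. There is no singular continuous part. An atom can occur only if $X$ is compound Poisson with drift, and then only at the value which $F$ takes on a path without jumps. Moreover, the distribution function has finite upper derivative outside a finite set, and at every exceptional point $s$ other than this value the operator $F - s$ factors as $y^\ast v y$. The process without jumps is included, and there we obtain the statement conjectured in \cite{Mai15}. Our subject, however, is the jumps, which remove two basic features of that case: multiple integrals can now be zero divisors, and their operator norms are not controlled by their $L^2$ norms.

The method has a parallel in \cite{Ans02}, where it is shown that the inner classes of a noncrossing partition contribute only scalars to a stochastic measure. Multiply a multiple integral $y$ on the left by an \emph{arbitrary} operator $w$, and join a new point on the left to one of the variables of $y$. The new class covers $w$, so $w$ is reduced to scalars, and what remains is a multiple integral of lower order. We prove that this operation, applied to a linear relation, preserves the null space of every state, normal or not. This gives a Euclidean algorithm for such null spaces, and from it the factorization above. Lowering the degree of a zero divisor in a similar way goes back to \cite{MSW17, CS16, Mai15}. The division procedure is modeled on Cohn's weak algorithm \cite{Coh06}, and obtaining relations by counting dimensions is familiar from \cite{Lin93}. For related algebraic results on factorizations of $F - s$ and on singularities of densities, see \cite{Vol20} and \cite{Kar26}.

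\section{Preliminaries}

\subsection{Notation}

Let $(Z, \nu)$ be a standard $\sigma$-finite measure space without atoms, split as $Z = Z_0 \sqcup Z_1$. The set $Z_0$ will carry the semicircular part and $Z_1$ the jumps; either may be empty. Denote by $\theta$ the indicator function of $Z_1$, and put $\mc{B} = L^2(Z) \cap L^\infty(Z)$. A set is \emph{small} if it is contained in $Z_1$ and has finite measure. Integrals over $Z$ and its powers are taken with respect to $\nu$.

Let $\mc{F} = \bigoplus_{n \geq 0} L^2(Z^n)$ be the full Fock space, with vacuum $\Omega$. The component of order $n$ of $x \in \mc{F}$ is denoted by $[x]_n$. If there is a last non-zero component, it is called $\tp(x)$, and its order is $\deg x$. For a tuple $z$, write $z^{op}$ for the reversed tuple, and put $f^\ast(z) = \overline{f(z^{op})}$. Finally, $[n] = \set{1, \ldots, n}$.

\subsection{The Fock representation}

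For $h \in \mc{B}$ define operators on $\mc{F}$ by
\begin{gather*}
a^+(h) f = h \otimes f, \qquad a^-(h) f = \int h(z) f(z, \cdot) \, d\nu(z), \\
(a^0(h) f)(z_1, \ldots, z_n) = \theta(z_1) h(z_1) f(z_1, \ldots, z_n),
\end{gather*}
with $a^-(h) \Omega = a^0(h) \Omega = 0$. The operator $a^-(h)$ makes sense for all $h \in L^2(Z)$. Put $Y(h) = a^+(h) + a^-(h) + a^0(h)$. Let $\mc{P}$ be the unital algebra and $\mc{A}$ the von Neumann algebra generated by the $Y(h)$, and let $\varphi$ be the vacuum state. By \cite{GSS92} or \cite[Lecture 13]{NS06}, the $Y(h)$ are centered, and their free cumulants are $\int h_1 h_2$ in order $2$ and $\int \theta h_1 \cdots h_n$ in order $n \geq 3$. These are cyclically invariant, so $\varphi$ is a trace. For a small set $S$, the operator $P(S) = Y(1_S) + \nu(S)$ has the free Poisson distribution of rate $\nu(S)$; in particular it is positive.

Define the Wick products (cf.\ \cite{BL09}) by $W(\emptyset) = 1$ and
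\begin{equation}
\label{Wick}
W(h_1, \ldots, h_n) = a^+(h_1) W(h_2, \ldots, h_n) + (a^-(h_1) + a^0(h_1)) a^-(h_2) \cdots a^-(h_n).
\end{equation}
We have the relations
\begin{align*}
a^-(h) a^+(k) &= \textstyle\int hk, & a^0(h) a^+(k) &= a^+(\theta h k), \\
a^-(h) a^0(k) &= a^-(\theta h k), & a^0(h) a^0(k) &= a^0(\theta h k),
\end{align*}
and they give
\begin{multline}
\label{Recursion}
Y(h_1) W(h_2, \ldots, h_n) = W(h_1, \ldots, h_n) \\
+ W(\theta h_1 h_2, h_3, \ldots, h_n) + \Bigl(\int h_1 h_2\Bigr) W(h_3, \ldots, h_n).
\end{multline}
Thus the Wick products span $\mc{P}$. Since $W(h_1, \ldots, h_n) \Omega = h_1 \otimes \cdots \otimes h_n$, the vacuum is cyclic, and so the trace $\varphi$ is faithful. We identify $x \in \mc{A}$ with the vector $x \Omega \in \mc{F} = L^2(\mc{A}, \varphi)$. The operator norm is $\norm{x}$, and the norm in $\mc{F}$ is $\norm{x}_2$.

\subsection{Multiple integrals}

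For $f \in L^2(Z^n)$ and $G \subset [n]$, let $f(z_G, \cdot)$ be the function obtained by fixing the variables with indices in $G$.

\begin{Defn}
The kernel $f$ is \emph{admissible} if
\[
\norm{f}_{ad} = \max_{G \subset [n]} \ \esssup_{z_G \in Z_1^G} \norm{f(z_G, \cdot)}_2 < \infty.
\]
Denote by $\mc{R}_n \subset \mc{F}$ the span of the admissible kernels of order at most $n$, with $\mc{R}_n = 0$ for $n < 0$, and put $\mc{R} = \bigcup_n \mc{R}_n$.
\end{Defn}

The term with $G = \emptyset$ is $\norm{f}_2$. Bounded kernels supported on the power of a set of finite measure are admissible, and if $Z_1 = \emptyset$ then all square-integrable kernels are.

For kernels $f, g$ of orders $n, m$, and with $s$ ranging over $Z^p$, put
\begin{align*}
(f \frown_p g)(a, b) &= \int f(a, s^{op}) g(s, b) \, ds, & &0 \leq p \leq \min(n,m), \\
(f \star_p g)(a, z, b) &= \theta(z) \int f(a, z, s^{op}) g(s, z, b) \, ds, & &0 \leq p < \min(n,m).
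\end{align*}

\begin{Lemma}
\label{Lem:Product}
$\mc{R}$ is a $\ast$-subalgebra of $\mc{A}$. For admissible $f, g$ of orders $n, m$, the adjoint of $f$ is $f^\ast$, $\norm{f} \leq (2n+1) \norm{f}_{ad}$, and
\begin{equation}
\label{Product}
f g = \sum_p f \frown_p g + \sum_p f \star_p g,
\end{equation}
with all terms admissible. In particular, $\tp(xy) = \tp(x) \otimes \tp(y)$ for non-zero $x, y \in \mc{R}$.
\end{Lemma}

\begin{proof}
For a Wick product $f$, the formulas for the product and the adjoint follow by iterating \eqref{Wick}. For $g \in \mc{P}$, both sides of \eqref{Product} are $L^2$-continuous in $f$. So \eqref{Product} describes the right action of $g$ on every $f \in L^2(Z^n)$. If $f$ is admissible, the Cauchy--Schwarz inequality shows that each of the $2n+1$ maps $g \mapsto f \frown_p g$, $g \mapsto f \star_p g$ has norm at most $\norm{f}_{ad}$ on $\mc{F}$. Their sum commutes with the right action of $\mc{P}$ and sends $\Omega$ to $f$, so it is an element of $\mc{A}$ with vector $f$. The formula for the adjoint extends by $L^2$-continuity.

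Next,
\[
\abs{(f \star_p g)(a, z, b)} \leq \theta(z) \norm{f(a, z, \cdot)}_2 \norm{g(\cdot, z, b)}_2.
\]
Estimating the factor coming from $f$ uniformly in $z \in Z_1$, we get $\norm{f \star_p g}_{ad} \leq \norm{f}_{ad} \norm{g}_{ad}$. The same holds for $\frown_p$. The only term of order $n+m$ in \eqref{Product} is $f \frown_0 g = f \otimes g$.
\end{proof}

\begin{Remark}
Formula \eqref{Product} is due to \cite{BS98} for $Z_1 = \emptyset$ and to \cite{BP14} for $Z_0 = \emptyset$. It is the form which the main theorem of \cite{Ans02} takes for general kernels. A product of two centered stochastic measures is a sum of the measures $\St_\sigma$ over partitions $\sigma$ which join the two factors by nested pairs. Each inner pair is replaced by a scalar. The outermost pair is replaced by the diagonal measure $Y(\theta h k) + \int h k$, whose two terms give $\star$ and $\frown$.
\end{Remark}

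\subsection{Free L\'evy processes}

A free L\'evy process with bounded values is determined in distribution by its mean $\alpha$, the variance $\kappa \geq 0$ of its semicircular part, and its L\'evy measure $\lambda$. The latter is carried by a bounded subset of $\mf{R} \setminus \set{0}$ and satisfies $\int x^2 \, d\lambda < \infty$. The free cumulants of $X(1)$ are $\alpha$, $\kappa + \int x^2 \, d\lambda$, and $\int x^n \, d\lambda$ for $n \geq 3$; see \cite[Lecture 13]{NS06}. Take
\[
Z = [0,1) \times \mf{R}, \qquad \nu = dt \otimes (\kappa \delta_0 + \lambda), \qquad Z_0 = [0,1) \times \set{0},
\]
and let $\chi(0) = 1$ and $\chi(x) = x$ for $x \neq 0$. The increments of the process can then be realized as $X(I) = \alpha \abs{I} + Y(1_I \otimes \chi)$.

If $f$ is the indicator function of a product of pairwise disjoint intervals $I_j$, one defines $\psi_n(f) = X(I_1) \cdots X(I_n)$. By \eqref{Recursion},
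\begin{equation}
\label{psi}
\psi_n(f) = \sum_{G \subset [n]} \alpha^{n - \abs{G}} f_G \otimes \chi^{\otimes \abs{G}},
\end{equation}
where $f_G$ is the integral of $f$ over the variables outside $G$. By linearity and $L^2$-continuity, \eqref{psi} extends $\psi_n$ to $L^2([0,1)^n)$. If $f$ is bounded, or if $\lambda = 0$, then $\psi_n(f) \in \mc{R}_n$.

\begin{Defn}
A kernel $f$ of order $n$ is \emph{wide} if there is no small set $E$ such that $f = 0$ almost everywhere on $(Z \setminus E)^n$. For $n = 0$ this means that $f \neq 0$. If $Z$ itself is small, define the linear functional
\[
\varepsilon(x) = \sum_n (-1)^n \int_{Z^n} [x]_n, \qquad x \in \mc{R}.
\]
\end{Defn}

\begin{Main}
Let $F \in \mc{R}$ be self-adjoint, of degree $d \geq 1$, with distribution $\mu$. Assume one of the following.
\begin{enumerate}
\item[(a)] $Z$ is small. In this case put $T = \set{\varepsilon(F)}$.
\item[(b)] The kernel $\tp(F)$ is wide. In this case put $T = \emptyset$.
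\end{enumerate}
Then $\mu$ has no singular continuous part and no atoms outside $T$. Moreover, the set
\[
\Sigma = \set{s \in \mf{R} : \limsup_{r \downarrow 0} \frac{\mu([s-r, s+r])}{r} = \infty}
\]
is finite, and for each $s \in \Sigma \setminus T$ there are $y, v \in \mc{R}$ with $\deg y \geq 1$ and $F - s = y^\ast v y$.
\end{Main}

\begin{Cor}
\label{Cor:Levy}
Let $X$ be a free L\'evy process with bounded values, and let $F = \sum_{n=0}^d \psi_n(f_n)$ be self-adjoint and non-constant, with all $f_n$ bounded. If $\kappa > 0$ or $\lambda$ is infinite, the distribution of $F$ is absolutely continuous. Otherwise it is absolutely continuous apart from at most one atom, located at
\[
\sum_{n=0}^d \gamma^n \int_{[0,1)^n} f_n, \qquad \text{where } \gamma = \alpha - \int x \, d\lambda(x).
\]
If $\lambda = 0$, the $f_n$ need only be square-integrable.
\end{Cor}

\begin{proof}
We may assume $f_d \neq 0$, so that $\tp(F) = f_d \otimes \chi^{\otimes d}$. If $\kappa > 0$, this kernel is non-zero on $Z_0^d$. If $\lambda$ is infinite and $E$ is small, then almost every time section of $Z \setminus E$ has positive measure, and $\chi$ vanishes nowhere. In both cases (b) holds. In the remaining case $Z_0$ is a null set and (a) holds, and \eqref{psi} gives $\varepsilon(\psi_n(f)) = \gamma^n \int f$.
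\end{proof}

\begin{Ex}
The atom does occur. Let $Z$ be small with $\nu(Z) < 1$, and let $p$ be the projection onto the kernel of $P(Z)$, so that $\state{p} = 1 - \nu(Z)$. Since $0 \leq P(S) \leq P(Z)$, we have $Y(h) p = -(\int h) p$ for all $h$. By \eqref{Recursion} and continuity, $x p = \varepsilon(x) p$ for all $x \in \mc{R}$. Thus $\mu(\set{\varepsilon(F)}) \geq 1 - \nu(Z)$.
\end{Ex}

\begin{Ex}
The square of a semicircular element has an unbounded density at $0$, so $\Sigma \setminus T$ can be non-empty. On the other hand, $\Sigma \subset T$ unless $\tp(F) = g^\ast \otimes k \otimes g$ for some kernels $k$ and $g$, with $g$ of positive order. For $d = 2$, this means that $\Sigma \subset T$ whenever the integral operator with kernel $\tp(F)$ has rank at least two.
\end{Ex}

\section{Proof of the theorem}

We begin with the operation described in the introduction.

\begin{Notation}
For $g \in L^2(Z^k)$, let $A(g)$ be the operator on $\mc{F}$ which sends a kernel $f$ of order at least $k$ to $g \frown_k f$, and kernels of lower order to $0$. Its norm is at most $\norm{g}_2$, and $A(h_1 \otimes \cdots \otimes h_k) = a^-(h_1) \cdots a^-(h_k)$. For $g \in \mc{F}$ put $A(g) = \sum_k A([g]_k)$; on $\mc{R}$ this is a finite sum. For $h \in \mc{B}$, $w \in \mc{F}$ and $y \in \mc{R}$, denote by $L_h w$ the vector $a^-(h) w$, and put
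\[
c_h(w, y) = A\bigl(a^+(h) w + a^0(h) w\bigr) y, \qquad \widehat{w} = [w]_0 + \theta [w]_1.
\]
Thus $\widehat{w}$ is a function on $Z$. For $w \in \mc{A}$ we have $[w]_0 = \state{w}$, and
\begin{equation}
\label{hat}
\int_S \widehat{w} = \state{w P(S)} \quad \text{for every small set } S.
\end{equation}
\end{Notation}

Let $f$ be admissible, $g \in L^2(Z^k)$ and $G \subset [k]$. If $g^\ast$ vanishes unless $z_G \in Z_1^G$, the Minkowski and Cauchy--Schwarz inequalities give
\begin{equation}
\label{Quotient}
\norm{A(g) f}_{ad} \leq \norm{f}_{ad} \int_{Z_1^G} \norm{g^\ast(z_G, \cdot)}_2 \, dz_G.
\end{equation}
For $G = \emptyset$ this reads $\norm{A(g) f}_{ad} \leq \norm{f}_{ad} \norm{g}_2$. In particular $L_h$ preserves $\mc{R}$.

\begin{Lemma}
\label{Lem:Inner}
Let $h \in \mc{B}$ and $n \geq 1$.
\begin{enumerate}
\item \label{Num:Lower}
For $y \in \mc{R}_n$ and $w \in \mc{F}$, we have $c_h(w, y) \in \mc{R}_{n-1}$,
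\[
[c_h(w,y)]_{n-1} = a^-(h \widehat{w}) [y]_n,
\]
and $\norm{c_h(w, y)} \leq C_{h,y} \norm{w}_2$.
\item \label{Num:Leibniz}
For $w, y \in \mc{R}$, we have $L_h(w y) = (L_h w) y + c_h(w, y)$.
\item \label{Num:Root}
For $x \in \mc{R}_n$, we have $\norm{L_h x} \leq C_h (\norm{x} + \sqrt{n} \norm{x}_2)$, where $C_h$ depends only on $h$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The vector $a^+(h) w + a^0(h) w$ has no component of order $0$, its component of order $1$ is $h \widehat{w}$, and its norm is at most $(\norm{h}_2 + \norm{h}_\infty) \norm{w}_2$. So the first part follows from \eqref{Quotient} and Lemma \ref{Lem:Product}.

Multiplying \eqref{Wick} on the left by $a^-(h)$, we get the identity between operators
\begin{equation}
\label{Operator}
a^-(h) \circ x = L_h x + A\bigl(a^+(h) x + a^0(h) x\bigr)
\end{equation}
for every Wick product $x$. On a fixed vector of $\mc{P}$, both sides depend $L^2$-continuously on the kernel of $x$. Hence \eqref{Operator} holds for all $x \in \mc{R}$. Applying it to the vector $y$, with $x = w$, gives the second part. For $x \in \mc{R}_n$, the last term in \eqref{Operator} has norm at most
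\[
(\norm{h}_2 + \norm{h}_\infty) \sum_{k=0}^n \norm{[x]_k}_2 \leq (\norm{h}_2 + \norm{h}_\infty) \sqrt{n+1} \norm{x}_2,
\]
which gives the third part.
\end{proof}

In part \eqref{Num:Leibniz}, the term $c_h(w, y)$ collects the partitions in which $h$ is joined to a variable of $y$. That class covers $w$, which is why part \eqref{Num:Lower} holds with no restriction on $w$.

\begin{Notation}
For a state $\rho$ on $\mc{A}$, not necessarily normal, put $\norm{x}_\rho = \rho(x^\ast x)^{1/2}$ and
\[
N_\rho = \set{y \in \mc{R} : \norm{y}_\rho = 0}.
\]
This is a proper left ideal of $\mc{R}$, closed in $\mc{R}$ in the operator norm.
\end{Notation}

Let $y_i \in N_\rho$ and $w_i \in \mc{R}$, and suppose that $x = \sum_i w_i y_i \in \mc{R}_n$ with $n \geq 1$. Since $(L_h w_i) y_i \in N_\rho$, Lemma \ref{Lem:Inner} gives
\begin{equation}
\label{Estimate}
\Bigl\Vert \sum_i c_h(w_i, y_i) \Bigr\Vert_\rho \leq C_h (\norm{x} + \sqrt{n} \norm{x}_2).
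\end{equation}

For a column $\mb{y} = (y_1, \ldots, y_k)^t$ with entries in $\mc{A}$, denote by $e(\mb{y})$ the largest projection $e \in M_k(\mc{A})$ with $e \mb{y} = 0$. The left and right supports of $\mb{y}$ are equivalent, so
\begin{equation}
\label{Dimension}
\sum_{i=1}^k \state{e(\mb{y})_{ii}} \geq k - 1.
\end{equation}

\begin{Lemma}
\label{Lem:Closure}
Let $y_1, \ldots, y_k \in N_\rho$ and $w_1, \ldots, w_k \in \mc{A}$ satisfy $\sum_i w_i y_i = 0$. Then $\sum_i c_h(w_i, y_i) \in N_\rho$ for all $h \in \mc{B}$.
\end{Lemma}

\begin{proof}
Assume $\norm{\mb{y}} \leq 1$, and put $e = e(\mb{y})$ and $Q = \mb{y}^\ast \mb{y}$. For a row $\mb{u}$ with entries in $\mc{R}$, let
\[
\mb{w}^{(n)} = \mb{u} (1 - \mb{y} \mb{y}^\ast)^n, \qquad x^{(n)} = \mb{w}^{(n)} \mb{y} = \mb{u} \mb{y} (1 - Q)^n.
\]
Then $x^{(n)}$ has degree $O(n)$, and $\norm{x^{(n)}} \rightarrow 0$. If $\mu_Q$ is the distribution of $Q$, then by bounded convergence
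\[
n \norm{x^{(n)}}_2^2 \leq \norm{\mb{u}}^2 \int_0^1 n t (1-t)^{2n} \, d\mu_Q(t) \rightarrow 0.
\]
So by \eqref{Estimate}, $\Vert \sum_i c_h(w_i^{(n)}, y_i) \Vert_\rho \rightarrow 0$. On the other hand, $\mb{w}^{(n)} \rightarrow \mb{u} e$ in $L^2$. By Lemma \ref{Lem:Inner}\eqref{Num:Lower}, the conclusion holds for the row $\mb{u} e$. The given row satisfies $\mb{w} = \mb{w} e$, so it is an $L^2$-limit of such rows, and the same continuity applies again.
\end{proof}

From now on we assume either (a) or (b). Call $y \in \mc{R}$ \emph{regular} if $\varepsilon(y) \neq 0$ in case (a), and if $y \neq 0$ and $\tp(y)$ is wide in case (b). The adjoint of a regular element is regular, and $F - s$ is regular for $s \notin T$. A regular element of degree $0$ is a non-zero scalar, and so does not belong to any $N_\rho$.

\begin{Lemma}
\label{Lem:Descent}
Let $y_1, \ldots, y_k \in N_\rho \cap \mc{R}_m$, with $y_1$ regular of degree $m$, and put $e = e(\mb{y})$. If the scalar matrix $M = (\state{e_{ij}})$ is invertible, then $N_\rho$ contains a regular element of degree less than $m$.
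\end{Lemma}

\begin{proof}
In case (a), the constant function $1$ belongs to $\mc{B}$, and we claim that
\begin{equation}
\label{Vacuum}
\varepsilon(c_1(w, y)) = \state{w y} - \state{w} \varepsilon(y), \qquad w \in \mc{A}, \ y \in \mc{R}.
\end{equation}
Indeed, $c_1(1, y) = L_1 y$, and $\varepsilon(L_1 y) = \state{y} - \varepsilon(y)$. If $w$ and $y$ are kernels of orders $j \geq 1$ and $n$, then $c_1(w, y) = A(1 \otimes w) y + A(w) y$. For $n > j$ the two terms have the same integral and consecutive orders, so they cancel under $\varepsilon$. For $n = j$ the sum is $\state{w y}$, and for $n < j$ it is $0$. This proves \eqref{Vacuum}. Now let $\mb{w}$ be the first row of $M^{-1} e$. Then $\mb{w} \mb{y} = 0$ and $\state{w_j} = \delta_{1j}$. The element $c = \sum_j c_1(w_j, y_j)$ lies in $N_\rho \cap \mc{R}_{m-1}$ by Lemma \ref{Lem:Closure}, and $\varepsilon(c) = -\varepsilon(y_1) \neq 0$.

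In case (b), consider the matrix function $\widehat{e}(z) = (\widehat{e_{ij}}(z))$. The difference $\widehat{e} - M$ is square-integrable and vanishes on $Z_0$. So outside some small set $S$, the matrix $\widehat{e}(z)$ is invertible, with uniformly bounded inverse. Given $h \in \mc{B}$ vanishing on $S$, we can therefore find $h_1, \ldots, h_k \in \mc{B}$ with $\sum_i h_i \widehat{e_{ij}} = \delta_{1j} h$. Put $g = \tp(y_1)$. By Lemmas \ref{Lem:Inner} and \ref{Lem:Closure},
\[
c = \sum_{i,j} c_{h_i}(e_{ij}, y_j) \in N_\rho \cap \mc{R}_{m-1}, \qquad [c]_{m-1} = a^-(h) g.
\]
It remains to choose $h$ so that $a^-(h) g$ is wide. Let $U$ be the set of $z' \in Z^{m-1}$ for which $g(\cdot, z')$ is non-zero in $L^2(Z \setminus S)$. Since $g$ is wide, $U \cap (Z \setminus E)^{m-1}$ has positive measure for every small $E$. Take functions $k_j \in \mc{B}$ vanishing on $S$, with dense span in $L^2(Z \setminus S)$ and with $\sum_j (\norm{k_j}_2 + \norm{k_j}_\infty) < \infty$. Put $h = \sum_j \gamma_j k_j$, where the $\gamma_j$ are independent and uniformly distributed on $[0,1]$. For almost every $z' \in U$, the number $(a^-(h) g)(z')$ is almost surely non-zero. By Fubini's theorem, for some choice of the $\gamma_j$ the kernel $a^-(h) g$ is non-zero almost everywhere on $U$, and hence wide.
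\end{proof}

\begin{Lemma}
\label{Lem:Principal}
If $N_\rho$ contains a regular element, then $N_\rho = \mc{R} y$, where $y$ is regular, has positive degree, and is an injective operator.
\end{Lemma}

\begin{proof}
Let $y$ be a regular element of $N_\rho$ of the least degree $m$. Then $m \geq 1$. By Lemma \ref{Lem:Descent} with $k = 1$, we have $e(y) = 0$. Since $\mc{A}$ is finite, $y$ is injective, and is invertible in the algebra of operators affiliated with $\mc{A}$.

Next let $y' \in N_\rho \cap \mc{R}_m$, and let $e = e(\mb{y})$ for $\mb{y} = (y, y')^t$. By Lemma \ref{Lem:Descent}, the matrix $(\state{e_{ij}})$ annihilates a non-zero vector of $\mf{C}^2$. Since $\varphi$ is faithful, $e \leq q$, where $q \in M_2(\mf{C})$ is the projection onto the orthogonal complement of that vector. By \eqref{Dimension}, $e = q$. Thus $q \mb{y} = 0$, so $y$ and $y'$ are linearly dependent. We conclude that $N_\rho \cap \mc{R}_m = \mf{C} y$.

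Now let $n > m$, assume that $N_\rho \cap \mc{R}_{n-1} \subset \mc{R} y$, and let $y' \in N_\rho$ have degree $n$. With the affiliated operator $B = y' y^{-1}$, put $w' = (1 + B B^\ast)^{-1}$ and $w = - w' B$. These operators belong to $\mc{A}$, and $w y + w' y' = 0$. By Lemma \ref{Lem:Closure}, for all $h \in \mc{B}$,
\[
c_h(w, y) + c_h(w', y') \in N_\rho \cap \mc{R}_{n-1} \subset \mc{R} y.
\]
The first term lies in $\mc{R}_{n-2}$. Taking components of order $n-1$, we get
\begin{equation}
\label{Divide}
a^-(h \widehat{w'}) \tp(y') \in L^2(Z^{n-1-m}) \otimes \tp(y).
\end{equation}
The operator $w'$ is positive and injective. So $\widehat{w'} = \state{w'} > 0$ on $Z_0$, and by \eqref{hat}, $\widehat{w'} > 0$ almost everywhere on $Z_1$. Hence the functions $h \widehat{w'}$ are dense in $L^2(Z)$, and \eqref{Divide} implies that $\tp(y') = g \otimes \tp(y)$ for some $g \in L^2(Z^{n-m})$. The kernel $g$ is a multiple of $\tp(y') \frown_m \tp(y)^\ast$, so it is admissible. Then $y' - g y \in N_\rho \cap \mc{R}_{n-1}$, and so $y' \in \mc{R} y$.
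\end{proof}

\begin{Cor}
\label{Cor:Atoms}
The measure $\mu$ has no atoms outside $T$.
\end{Cor}

\begin{proof}
Suppose that $s \notin T$ and $(F - s) p = 0$ for a projection $p \neq 0$. For the state $\rho(x) = \state{p x p} / \state{p}$, the ideal $N_\rho$ consists of the $y$ with $y p = 0$. It contains the regular element $F - s$ but no injective operator, contrary to Lemma \ref{Lem:Principal}.
\end{proof}

To treat the points of $\Sigma$ we also need the transpose of the map $w \mapsto c_h(w, y)$.

\begin{Lemma}
\label{Lem:Transpose}
Let $\beta$ be a bounded linear functional on $\mc{A}$, $h \in \mc{B}$, and $y \in \mc{R}_n$. There is a unique element $D_h^\beta y \in \mc{R}_n$ such that
\[
\state{w \, D_h^\beta y} = \beta(c_h(w, y)), \qquad w \in \mc{R}.
\]
It has the following properties.
\begin{enumerate}
\item \label{Num:Derivation}
For $p, q \in \mc{R}$, $D_h^\beta (p q) = p \, D_h^\beta q + D_h^{\beta'} p$, where $\beta'(x) = \beta(x q)$.
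\item \label{Num:NotIn}
If $\beta(1) = 1$ and $\deg y \geq 1$, then $D_h^\beta y \notin y \mc{R}$ for some $h$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By \eqref{Quotient} with $G = \emptyset$ and Lemma \ref{Lem:Product}, the functional $g \mapsto \beta(A(g) y)$ is bounded on $L^2(Z^k)$ for each $k \leq n$. So it equals $g \mapsto g \frown_k b_k$ for some $b_k \in L^2(Z^k)$. By \eqref{Quotient} with general $G$, and the duality between $L^1$ and $L^\infty$ spaces of $L^2$-valued functions, $b_k$ is admissible. Also $b_n = \beta(1) [y]_n$. The required element is
\[
D_h^\beta y = \sum_{k=1}^n \Bigl( \int b_k(\cdot, z) h(z) \, d\nu(z) + \theta(z_k) h(z_k) b_k \Bigr),
\]
and it is unique because $\mc{R}$ is dense in $\mc{F}$. Lemma \ref{Lem:Inner}\eqref{Num:Leibniz} gives $c_h(w, pq) = c_h(wp, q) + c_h(w, p) q$, which proves the first property.

For the second, let $n = \deg y$ and $g = \tp(y) = b_n$, and suppose that $D_h^\beta y \in y \mc{R}$ for all $h$. By comparing degrees, $D_h^\beta y = \ell(h) y$ for a scalar $\ell(h)$. The components of order $n$ give
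\begin{equation}
\label{Eigen}
\theta(z_n) h(z_n) g = \ell(h) g.
\end{equation}
If $h$ is supported in $Z_0$, then $\ell(h) = 0$, and the components of order $n - 1$ give $\int g(\cdot, z) h(z) \, d\nu(z) = 0$. So $g$ vanishes for $z_n \in Z_0$. Since $\nu$ has no atoms, there is then a small set $E$ such that $1_E(z_n) g$ is neither $0$ nor $g$. This contradicts \eqref{Eigen} with $h = 1_E$.
\end{proof}

\begin{Lemma}
\label{Lem:Factor}
For each $s \in \Sigma \setminus T$ there are a state $\rho$ and elements $u, y \in \mc{R}$ of positive degree such that
\[
F - s = u y, \qquad N_\rho = \mc{R} y, \qquad u^\ast \in N_\rho.
\]
\end{Lemma}

\begin{proof}
We first construct $\rho$. After rescaling, $\norm{F - s} \leq 1$. For odd $k$, consider the polynomial of degree $k - 1$
\[
V_k(t) = \frac{\sin(k \arcsin t)}{k t}.
\]
On $[-1, 1]$ it satisfies $\abs{V_k(t)} \leq 1$ and $\abs{t V_k(t)} \leq 1/k$, and $V_k(t) \geq 2/\pi$ for $\abs{t} \leq 1/k$. Put $v_k = V_k(F - s)$. Since $s \in \Sigma$, we have $k \norm{v_k}_2^2 \rightarrow \infty$ along some sequence of odd $k$, to which we now restrict. The operators $w_k = v_k^2 / \norm{v_k}_2^2$ are positive, have trace $1$ and degree $O(k)$, and satisfy
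\begin{equation}
\label{Peak}
\begin{aligned}
\norm{w_k (F - s)} &\leq \frac{1}{k \norm{v_k}_2^2} \rightarrow 0, \\
\sqrt{k} \norm{w_k (F - s)}_2 &\leq \frac{1}{\sqrt{k} \norm{v_k}_2} \rightarrow 0.
\end{aligned}
\end{equation}
Let $\rho$ be a weak$^\ast$ cluster point of the states $x \mapsto \state{w_k x}$. By \eqref{Peak}, $F - s \in N_\rho$. By Lemma \ref{Lem:Principal}, $N_\rho = \mc{R} y$ with $y$ regular, and so $F - s = u y$ for some $u \in \mc{R}$.

Let $\beta = \rho(x' \, \cdot)$ with $x' \in \mc{R}$, let $h \in \mc{B}$, and put $b = D_h^\beta y$. For $x \in \mc{R}$,
\[
\abs{\state{w_k u b x}} = \abs{\beta(c_h(x w_k u, y))} \leq \norm{x'} \norm{c_h(x w_k u, y)}_\rho.
\]
Since $(x w_k u) y = x w_k (F - s)$, the right-hand side tends to $0$ by \eqref{Estimate} and \eqref{Peak}. Thus $\rho(u b x) = 0$. Taking $x = (u b)^\ast$, we get
\begin{equation}
\label{Critical}
(D_h^\beta y)^\ast u^\ast \in N_\rho \quad \text{for all such } \beta \text{ and } h.
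\end{equation}

Suppose that $u^\ast \notin N_\rho$. Then $\rho'(x) = \rho(u x u^\ast) / \rho(u u^\ast)$ is a state, and $N_{\rho'} = \set{x \in \mc{R} : x u^\ast \in N_\rho}$. This ideal contains the regular element $y^\ast$, because $y^\ast u^\ast = F - s$. So by Lemma \ref{Lem:Principal}, $N_{\rho'} = \mc{R} p^\ast$ with $\deg p \geq 1$. Hence $y = p q$ for some $q \in \mc{R}$, and by \eqref{Critical} all the elements $D_h^\beta y$ lie in $p \mc{R}$. Since $q \neq 0$ and $\deg q < \deg y$, we have $q \notin N_\rho$. Take $\beta = \rho(q^\ast \, \cdot) / \rho(q^\ast q)$ and $\beta' = \beta(\cdot \, q)$, so that $\beta'(1) = 1$. By Lemma \ref{Lem:Transpose}\eqref{Num:Derivation},
\[
D_h^{\beta'} p = D_h^\beta y - p \, D_h^\beta q \in p \mc{R}
\]
for all $h$. This contradicts Lemma \ref{Lem:Transpose}\eqref{Num:NotIn}. Therefore $u^\ast \in N_\rho$, and in particular $u$ has positive degree.
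\end{proof}

\begin{Lemma}
\label{Lem:Finite}
There is a finite-dimensional subspace $V \subset \mc{R}$ which contains both factors of every factorization $F - s = u y$ with $s \in \mf{R}$ and $u, y \in \mc{R}$ of positive degree.
\end{Lemma}

\begin{proof}
It suffices to consider factorizations with given degrees $\deg u = n$ and $\deg y = m$, where $n + m = d$. The equation $\tp(u) \otimes \tp(y) = \tp(F)$ determines each of the two kernels up to a scalar. So after rescaling we may assume that $\tp(u) = f$ and $\tp(y) = g$ are the same for all these factorizations.

For $k \geq 1$, consider the linear map $\Phi_k(a, b) = f \otimes b + a \otimes g$, where $a$ and $b$ are kernels of orders $n - k$ and $m - k$, and a kernel of negative order is $0$. Its null space has dimension at most $1$. Indeed, if $\Phi_k(a, b) = 0$ and $(a, b) \neq 0$, then both $a$ and $b$ are non-zero. Integrating the first $n - k$ variables against $\bar{a}$ shows that $g = g' \otimes b$ for some $g'$. This determines $b$ up to a scalar, and $b$ determines $a$.

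We now construct finite-dimensional spaces $V_k \subset \mc{R}$ such that in each factorization,
\[
u = u' + u'', \quad y = y' + y'', \qquad u', y' \in V_k, \quad u'' \in \mc{R}_{n-k}, \quad y'' \in \mc{R}_{m-k}.
\]
Let $V_1$ be the span of $f$ and $g$. Given $V_k$ with $k < d$, the element
\[
F - s - u' y' = u' y'' + u'' y' + u'' y''
\]
lies in the finite-dimensional space spanned by $1$, $F$ and the products of two elements of $V_k$. Its component of order $d - k$ is $\Phi_k([u'']_{n-k}, [y'']_{m-k})$. So the kernels $[u'']_{n-k}$ and $[y'']_{m-k}$, taken over all the factorizations, span a finite-dimensional space. Adding it to $V_k$ gives $V_{k+1}$. Since $n, m < d$, the space $V_d$ contains all $u$ and $y$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
In Lemma \ref{Lem:Factor} we have $u^\ast \in \mc{R} y$, which gives the factorization $F - s = y^\ast v y$. The singular part of $\mu$ is carried by $\Sigma$, by the differentiation theorem for measures on the line. So in view of Corollary \ref{Cor:Atoms}, it remains to show that $\Sigma \setminus T$ is finite. We do this by a version of Sard's theorem.

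Enlarge the space $V$ of Lemma \ref{Lem:Finite} so that it contains $1$ and $F$ and is closed under adjoints. Let $V^2$ be the span of the products of two elements of $V$. Consider the set $\mc{C}$ of quadruples $(s, \rho, a, b)$, where $s \in \mf{R}$, $\rho$ is a linear functional on $V^2$, and $a, b \in V$, such that
\begin{gather*}
\rho(1) = 1, \qquad \rho(x^\ast x) \geq 0 \text{ for all } x \in V, \\
\rho(a^\ast a) = \rho(b^\ast b) = 0, \qquad a^\ast b = F - s.
\end{gather*}
This is a semialgebraic subset of a finite-dimensional real vector space. By Lemmas \ref{Lem:Factor} and \ref{Lem:Finite}, with $a = u^\ast$ and $b = y$, its projection to the $s$-axis contains $\Sigma \setminus T$.

We use three standard facts \cite{vdD98}. The projection of a semialgebraic set to a line is a finite union of points and intervals; this projection has a semialgebraic section; and a semialgebraic function of one variable is differentiable outside a finite set. So if $\Sigma \setminus T$ is infinite, there is a differentiable map $s \mapsto (s, \rho_s, a_s, b_s) \in \mc{C}$ on an open interval. By the Cauchy--Schwarz inequality, $\rho_s(a_s^\ast b_s) = 0$, that is, $\rho_s(F) = s$. Fix $t$ in the interval. Then
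\[
\abs{s - t}^2 = \abs{\rho_s(F - t)}^2 = \abs{\rho_s(a_t^\ast b_t)}^2 \leq \rho_s(a_t^\ast a_t) \, \rho_s(b_t^\ast b_t).
\]
Each factor on the right is a non-negative differentiable function of $s$ which vanishes at $s = t$. Hence each is $o(\abs{s - t})$ as $s \rightarrow t$, which is a contradiction.
\end{proof}

\begin{Remark}[Scope of the argument]
The hypotheses (a) and (b) are used only to provide a class of regular elements for which Lemma \ref{Lem:Descent} holds. Between them they cover all the processes in Corollary \ref{Cor:Levy}. They do not cover every self-adjoint element of $\mc{R}$: when $Z$ is not small, a kernel which depends on the sizes of the jumps need not be wide. We also leave open the case of unbounded integrals, for which the polynomial approximations in Lemmas \ref{Lem:Closure} and \ref{Lem:Factor} are not available.
\end{Remark}

\begin{thebibliography}{ACSY21}

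\bibitem[And14]{And14} G.~W. Anderson, \emph{Preservation of algebraicity in free probability}, arXiv:1406.6664.

\bibitem[Ans00]{Ans00} M.~Anshelevich, \emph{Free stochastic measures via noncrossing partitions}, Adv. Math. \textbf{155} (2000), 154--179.

\bibitem[Ans02]{Ans02} M.~Anshelevich, \emph{Free stochastic measures via noncrossing partitions II}, Pacific J. Math. \textbf{207} (2002), 13--30.

\bibitem[ACSY21]{ACSY21} O.~Arizmendi, G.~C\'ebron, R.~Speicher, and S.~Yin, \emph{Universality of free random variables: atoms for non-commutative rational functions}, arXiv:2107.11507.

\bibitem[BM18]{BM18} M.~Banna and T.~Mai, \emph{H\"older continuity of cumulative distribution functions for noncommutative polynomials under finite free Fisher information}, arXiv:1809.11153.

\bibitem[BB04]{BB04} S.~T. Belinschi and H.~Bercovici, \emph{Atoms and regularity for measures in a partially defined free convolution semigroup}, Math. Z. \textbf{248} (2004), 665--674.

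\bibitem[BV93]{BV93} H.~Bercovici and D.~Voiculescu, \emph{Free convolution of measures with unbounded support}, Indiana Univ. Math. J. \textbf{42} (1993), 733--773.

\bibitem[BS98]{BS98} P.~Biane and R.~Speicher, \emph{Stochastic calculus with respect to free Brownian motion and analysis on Wigner space}, Probab. Theory Related Fields \textbf{112} (1998), 373--409.

\bibitem[BP14]{BP14} S.~Bourguin and G.~Peccati, \emph{Semicircular limits on the free Poisson chaos: counterexamples to a transfer principle}, J. Funct. Anal. \textbf{267} (2014), 963--997.

\bibitem[BL09]{BL09} M.~Bo\.zejko and E.~Lytvynov, \emph{Meixner class of non-commutative generalized stochastic processes with freely independent values I}, Comm. Math. Phys. \textbf{292} (2009), 99--129.

\bibitem[CS16]{CS16} I.~Charlesworth and D.~Shlyakhtenko, \emph{Free entropy dimension and regularity of non-commutative polynomials}, J. Funct. Anal. \textbf{271} (2016), 2274--2292.

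\bibitem[Coh06]{Coh06} P.~M. Cohn, \emph{Free ideal rings and localization in general rings}, Cambridge University Press, 2006.

\bibitem[vdD98]{vdD98} L.~van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge University Press, 1998.

\bibitem[GSS92]{GSS92} P.~Glockner, M.~Sch\"urmann, and R.~Speicher, \emph{Realization of free white noises}, Arch. Math. \textbf{58} (1992), 407--416.

\bibitem[HW22]{HW22} H.-W. Huang and J.-C. Wang, \emph{Regularity results for free L\'evy processes}, arXiv:2203.00421.

\bibitem[Kar26]{Kar26} V.~Kargin, \emph{An algebraic characterization of non-singular matrix semicircles}, arXiv:2604.23089.

\bibitem[Lin93]{Lin93} P.~A. Linnell, \emph{Division rings and group von Neumann algebras}, Forum Math. \textbf{5} (1993), 561--576.

\bibitem[Mai15]{Mai15} T.~Mai, \emph{Regularity of distributions of Wigner integrals}, arXiv:1512.07593.

\bibitem[MSW17]{MSW17} T.~Mai, R.~Speicher, and M.~Weber, \emph{Absence of algebraic relations and of zero divisors under the assumption of full non-microstates free entropy dimension}, Adv. Math. \textbf{304} (2017), 1080--1107.

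\bibitem[NS06]{NS06} A.~Nica and R.~Speicher, \emph{Lectures on the combinatorics of free probability}, Cambridge University Press, 2006.

\bibitem[NP13]{NP13} I.~Nourdin and G.~Peccati, \emph{Poisson approximations on the free Wigner chaos}, Ann. Probab. \textbf{41} (2013), 2709--2723.

\bibitem[Sat99]{Sat99} K.~Sato, \emph{L\'evy processes and infinitely divisible distributions}, Cambridge University Press, 1999.

\bibitem[Shi80]{Shi80} I.~Shigekawa, \emph{Derivatives of Wiener functionals and absolute continuity of induced measures}, J. Math. Kyoto Univ. \textbf{20} (1980), 263--289.

\bibitem[SS15]{SS15} D.~Shlyakhtenko and P.~Skoufranis, \emph{Freely independent random variables with non-atomic distributions}, Trans. Amer. Math. Soc. \textbf{367} (2015), 6267--6291.

\bibitem[Vol20]{Vol20} J.~Vol\v{c}i\v{c}, \emph{Free Bertini's theorem and applications}, Proc. Amer. Math. Soc. \textbf{148} (2020), 3661--3671.

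\end{thebibliography}

\end{document}
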